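\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Rp}{Re}
\DeclareMathOperator{\Ip}{Im}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\CC{\mathbb C}
\def\OO{\mathcal O}
\def\UU{\mathcal U}
\def\NN{\mathcal N}
\def\BB{\mathcal B}
\def\TT{\mathcal T}
\def\DD{\mathcal D}
\def\GG{\mathcal G}
\def\XX{\mathcal X}
\def\cC{\mathcal C}
\def\ee{\mathbf e}
\def\fg{\mathfrak g}
\def\uns{\mathrm u}
\def\aux{\mathrm{aux}}
\def\lk{\langle k\rangle}

\title[Radiationless multikinks]{On radiationless traveling multikinks in the discrete sine-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A kink moving through the discrete sine-Gordon (Frenkel--Kontorova) chain resonates with a phonon and is expected to radiate. Peyrard and Kruskal found numerically in 1984 that groups of kinks can nevertheless travel steadily at particular speeds. For small lattice spacing, and for speeds with a single resonant phonon, we prove that exact radiationless traveling waves exist with every topological charge $|N|\ge2$, and that none exists with charge $0$ or $\pm1$. The proof rests on an asymptotic formula, with a nonzero Stokes constant, for the exponentially small wave emitted by one kink.
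\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kinks are fronts that join two ground states of a nonlinear medium. In a Lorentz invariant field theory they move freely at any subsonic speed. In a lattice, a moving kink has the same speed as some linear wave and tends to lose energy to it. In terms of spatial dynamics, the ground states are saddle-center points. A kink that moves without radiation is a heteroclinic orbit between two of them, and such orbits are exceptional.

The basic example is the chain introduced by Frenkel and Kontorova \cite{FK} to describe a moving dislocation. In the simulations of Peyrard and Kruskal \cite{PK} a single kink radiates and slows down, while groups of two or more kinks keep a constant speed. These multikinks were later computed as traveling waves in \cite{SZE,ACR}. According to \cite{ACR}, they occur at isolated speeds, and only where there is just one resonant phonon.

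The analytical results concern approximations or modifications of the problem. Multikinks were studied for a fourth-order differential equation and a piecewise parabolic potential in \cite{CK}, and for nonlocal models reducible to differential equations in \cite{AEL}. The closest work on the chain itself is that of Iooss and Pelinovsky \cite{IP}. They derived a fourth-order normal form near the speed of sound and found numerically that it has no monotone single kink. Under generic assumptions, they proved that its solutions with oscillatory tails persist in the lattice. Buffoni, Schwetlick and Zimmer \cite{BSZ1,BSZ2} constructed waves, allowed to oscillate at infinity, for perturbations of a piecewise quadratic potential, and they point out that the original problem is largely open. The waves of \cite{KZ,So} join maxima of the potential and not ground states.

To our knowledge, no traveling wave joining ground states of the standard chain has been proved to exist, and the single kink has not been ruled out. We settle both questions for small lattice spacing, in the range of speeds singled out in \cite{ACR}.

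\subsection{Main model}

For $h>0$, the discrete sine-Gordon equation is
\[
\ddot u_n=u_{n+1}-2u_n+u_{n-1}-h^2\sin u_n,\qquad n\in\mathbb Z.
\]
After a rescaling of time, $h$ is the lattice spacing. Traveling waves $u_n(t)=u(n-ct)$ satisfy the advance-delay equation
\begin{equation}\label{eq:main}
c^2u''(x)=u(x+1)-2u(x)+u(x-1)-h^2\sin u(x).
\end{equation}
A \emph{kink of charge} $N\in\mathbb Z$ is a nonconstant solution $u\in C^2(\R)$ with
\[
\lim_{x\to-\infty}u(x)=0,\qquad\lim_{x\to+\infty}u(x)=2\pi N.
\]
With $D=-i\partial_x$, equation \eqref{eq:main} reads $L(D)u=h^2g(u)$, where
\[
L=L_0+h^2,\qquad L_0(k)=4\sin^2(k/2)-c^2k^2,\qquad g(u)=u-\sin u.
\]
Let $c_*=\max_{t\ge\pi}|\sin t|/t\approx0.2172$. For $c\in(c_*,1)$, the real zeros of $L_0$ are a double zero at the origin and two simple zeros $\pm k_0$. Here $k_0\in(0,2\pi)$ is defined by $\sin(k_0/2)=ck_0/2$. It decreases with $c$, and $L_0'(k_0)<0$. For small $h$ these zeros become zeros $\pm i\eps$ and $\pm\omega$ of $L$, with
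\begin{equation}\label{eq:roots}
\eps=\frac h{\sqrt{1-c^2}}+\OO(h^3),\qquad\omega=k_0+\OO(h^2).
\end{equation}
The continuum approximation $u''=\eps^2\sin u$ has the kink
\[
u_0(x)=4\arctan e^{\eps x},
\]
whose singularities nearest to the real line are $\pm iy$, with $y=\pi/(2\eps)$. It has no kinks of charge $|N|\ge2$.

\subsection{Main result and the method of proof}

In the lattice the situation is the opposite.

\begin{theorem}\label{thm:main}
Let $J\subset(c_*,1)$ be a compact interval of positive length. There exist $\delta_0>h_0>0$ with the following properties.
\begin{enumerate}
\item For $h\in(0,h_0)$ and $c\in J$, equation \eqref{eq:main} has at most one kink, up to translation and sign. If it exists, its charge satisfies $|N|\ge2$, it converges exponentially at both ends, and $u-\pi N$ is odd about some point.
\item For every $h\in(0,h_0)$ and every $N\ge2$, there are at least $h^{-1}(\delta_0/h)^{\lfloor N/2\rfloor}$ speeds $c\in J$ for which \eqref{eq:main} has a kink of charge $N$.
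\item For every $c\in J$ and every large integer $n$, equation \eqref{eq:main} has a kink of charge $2$ at a value
\[
h=h_n=k_0\sqrt{\frac{1-c^2}{2n}}\left[1+\OO\left(\frac{\log n}{\sqrt n}\right)\right].
\]
\end{enumerate}
\end{theorem}

Note that $h_0$ does not depend on $N$. From now on $J$ is fixed and $h$ is small enough. The constants in $\OO(\cdot)$, $\lesssim$ and $\asymp$ depend only on $J$.

We prove the theorem by reducing \eqref{eq:main} exactly to a flow in four dimensions. Define the positive numbers
\[
a=\frac{2i\eps h^2}{L'(i\eps)},\quad b=-\frac{2\omega h^2}{L'(\omega)},\quad\mu=\frac a{\eps^2},\quad\nu=\frac b{\omega^2},\quad\gamma=\omega\sqrt{\frac ab}.
\]
They satisfy $\mu=1+\OO(\eps^2)$, $b\asymp\eps^2$ and $\gamma\asymp1$. Proposition \ref{prop:red} below gives a Lipschitz function $\UU$ of $X=(q,p,Z)\in\R^2\times\CC$, close to $q+\Rp Z$, such that $u=\UU(X)$ solves \eqref{eq:main} whenever
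\begin{equation}\label{eq:sys}
q'=p,\qquad p'=\eps^2q-a\,g(\UU(X)),\qquad Z'=-i\omega Z+\frac{ib}\omega\,g(\UU(X)).
\end{equation}
The variable $Z$ is the amplitude of the resonant phonon. Kinks of charge $N$ correspond one to one to nonconstant solutions going from $0$ to $2N\ee$, where $\ee=(\pi\mu,0,\pi\nu)$. The system is invariant under $X\mapsto-X$ and $X\mapsto X+2\ee$. It is also reversible with respect to
\[
\Psi_m(q,p,Z)=2m\ee+(-q,p,-\overline Z),\qquad m\in\mathbb Z,
\]
whose fixed plane is $\Pi_m=\{q=m\pi\mu,\ \Rp Z=m\pi\nu\}$.

The next theorem measures the wave emitted by one kink.

\begin{theorem}\label{thm:split}
System \eqref{eq:sys} has a solution $X^\uns=(q^\uns,p^\uns,Z^\uns)$ which tends to $0$ exponentially as $x\to-\infty$ and satisfies $q^\uns(0)=\pi\mu$ and $p^\uns>0$ on $\R$. It depends continuously on $(c,h)$. Up to translation and sign, it is the only nonzero solution tending to $0$ at $-\infty$.

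Moreover, there is a continuous function $\Theta(c)>0$ such that, uniformly on $J$ as $h\to0$,
\begin{equation}\label{eq:S}
S:=2\big(\Rp Z^\uns(0)-\pi\nu\big)=\frac{4\pi\big(\Theta(c)+o(1)\big)}{k_0L_0'(k_0)}\exp\left(-\frac{\pi k_0\sqrt{1-c^2}}{2h}\right).
\end{equation}
\end{theorem}

The number $S$ is the difference, on the section $q=\pi\mu$, between the unstable orbit of $0$ and the stable orbit of $2\ee$. Since $S\ne0$, the unstable orbit misses $2\ee$ and goes on to make further kinks. Let $x_m$ be the time at which $q^\uns=m\pi\mu$, if there is one, and put
\[
\alpha_j=\frac{Z^\uns(x_{2j-1})-2j\pi\nu+\overline{Z^\uns(0)}}S,\qquad\beta_j=\frac{Z^\uns(x_{2j})-2j\pi\nu}S.
\]
Thus $S\alpha_j$ is the wave that leaves the $j$-th kink. We have $x_1=0$, $\alpha_1=1$ and
\begin{equation}\label{eq:crit}
X^\uns(x_{2j})\in\Pi_{2j}\iff\Rp\beta_j=0,\qquad X^\uns(x_{2j-1})\in\Pi_{2j-1}\iff\Rp\alpha_j=\tfrac12.
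\end{equation}

\begin{theorem}\label{thm:rec}
Suppose that $x_{2j-1}$ exists and $\frac12\le|\alpha_j|\le2$. Then $x_{2j}$ and $x_{2j+1}$ exist and, uniformly in $j$,
\begin{align*}
\beta_j&=\alpha_je^{-i\omega(x_{2j}-x_{2j-1})}(1+\OO(\eps)),\\
\alpha_{j+1}-1&=\beta_je^{-i\omega(x_{2j+1}-x_{2j})}(1+\OO(\eps)),\\
\omega(x_{m+1}-x_m)&=\Phi-\frac\omega\eps\log|\alpha_j|+\OO(|\log\eps|),\qquad m=2j-1,\ 2j,
\end{align*}
where $\Phi=\frac\omega\eps\log\frac{8\eps}{\gamma|S|}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Uniqueness follows from Theorem \ref{thm:split}. Since $q^\uns$ is strictly increasing, a kink given by $X^\uns$ has $N\ge1$. Then $2\pi N-u(-x)$ is also a kink of charge $N$, hence a translate of $u$. So $u$ is symmetric, it converges exponentially at both ends, and $X^\uns$ meets $\Pi_N$. As $\alpha_1=1$, condition \eqref{eq:crit} excludes $N=1$.

(2) Conversely, if $X^\uns$ meets $\Pi_N$, then it gives a kink of charge $N$ by reversibility. The sections $q=m\pi\mu$ are crossed transversally, so $x_m$, $\alpha_j$ and $\beta_j$ are continuous in $(c,h)$ wherever they are defined. By \eqref{eq:roots} and \eqref{eq:S},
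\begin{equation}\label{eq:Phi}
\Phi=\frac{\pi k_0^2(1-c^2)}{2h^2}+\OO\left(\frac{|\log h|}h\right).
\end{equation}
Put $A_1=4\pi\delta_0/h^2$ and $A_j=4\pi\delta_0/h$ for $j\ge2$. Say that a compact interval $J'\subset J$ has \emph{order} $j$ if
\begin{itemize}
\item $\alpha_1,\dots,\alpha_j$ are defined on $J'$ and have modulus in $[\frac34,\frac54]$;
\item continuous arguments of $\beta_j$ and of $\alpha_{j+1}-1$ each change by at least $A_j$ between the endpoints of $J'$.
\end{itemize}
The function $k_0^2(1-c^2)$ is strictly decreasing. By Theorem \ref{thm:rec} and \eqref{eq:Phi}, $J$ has order $1$ if $\delta_0$ is small.

Let $J'$ have order $j$. It contains at least $A_j/(4\pi)$ zeros of $\Rp\beta_j$, which give kinks of charge $2j$. It also contains at least $A_j/(4\pi)$ disjoint intervals on which $\alpha_{j+1}-1$ stays in the closed upper half-plane, is positive at one end and is negative at the other. On each of them $0.7\le|\alpha_{j+1}-1|\le1.3$. Hence $\alpha_{j+1}\ge1.7$ at one end and $|\alpha_{j+1}|\le0.3$ at the other. Each therefore contains a point with $\Rp\alpha_{j+1}=\frac12$, which gives a kink of charge $2j+1$. Each also contains an interval $J''$ on which $\frac34\le|\alpha_{j+1}|\le\frac54$, with the two bounds attained at the two endpoints.

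We apply this construction repeatedly, starting from $J$, and claim that every $J''$ has order $j+1$. When $j=1$, the function $\arg(\alpha_2-1)=-2\Phi+\OO(|\log h|)$ varies by at most $\pi$ on $J''$. So $\Phi$ varies by $\OO(|\log h|)$ on $J''$, and hence on all intervals constructed inside it. For any $j$ we have $\arg\alpha_{j+1}\in[0,\pi]$ on $J''$. Theorem \ref{thm:rec} now gives, on $J''$,
\begin{align*}
\arg\beta_{j+1}&=\mathrm{const}+\frac\omega\eps\log|\alpha_{j+1}|+\OO(|\log h|),\\
\arg(\alpha_{j+2}-1)&=\mathrm{const}+\frac{2\omega}\eps\log|\alpha_{j+1}|+\OO(|\log h|).
\end{align*}
Since $\log\frac34<0<\log\frac54$, the claim holds with $\delta_0$ and $h_0$ independent of $j$. We obtain at least $A_1\cdots A_j/(4\pi)^j=h^{-1}(\delta_0/h)^j$ speeds for each of the charges $2j$ and $2j+1$.

(3) For fixed $c$, the function $\arg\beta_1=-\Phi+\OO(|\log h|)$ is continuous in $h$. By \eqref{eq:Phi}, it takes the value $-(n+\frac12)\pi$ at some $h_n$ of the stated form.
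\end{proof}

\subsection{Exponentially small splitting and interference}

Formula \eqref{eq:S} is an exponentially small splitting of separatrices. The standard method for such problems is due to Lazutkin and was completed in \cite{Ge}. It continues the invariant manifolds up to a complex singularity of the limiting orbit. See \cite{BGM,BGLP} for recent results on maps and differential equations, and \cite{OPB} for a formal and numerical treatment of moving $\phi^4$ kinks.

Our starting point is the work of Baldom\'a, Guardia and Pelinovsky \cite{BGP}, who proved a conjecture of \cite{AMP} for a fourth-order differential equation. We take three ideas from it. First, two singularities at the same height contribute waves of equal size, which cancel at a sequence of parameter values. Second, the contribution of one singularity is found by comparing an invariant manifold with a symmetric auxiliary solution. Third, a sign property of the inner equation shows that the Stokes constant is not zero.

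In \cite{BGP} both singularities belong to one limiting orbit. Here $u_0$ has only one singularity at height $y$, so the singularities that interfere must belong to different kinks. Their distance, about $\pi k_0/\eps^2$, is not given in advance. It is set by the exponentially small wave itself. The logarithmic dependence of a phase on an amplitude near a saddle-center goes back to \cite{MHO}, and bound states of radiating solitary waves were constructed formally in \cite{CA}. The steps of our proof are as follows.
\begin{enumerate}
\item We reduce \eqref{eq:main} to \eqref{eq:sys}. This is a center manifold reduction in the spirit of \cite{IK,FS}. It is global because $h^2g$ has a small global Lipschitz constant.
\item We follow orbits on the zero level of a first integral, and obtain Theorem \ref{thm:rec}.
\item We use the first integral to turn \eqref{eq:main} into a cubic equation for $u'$. The auxiliary solution solves this equation at all wavenumbers up to a distance $2\eps$ from the resonance.
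\item We pass to the inner limit, which is a Volterra equation in the wavenumber. Such equations appear in the formal method of \cite{AY}. Ours has a positive kernel, which gives $\Theta>0$.
\item We compare the unstable orbit with the auxiliary solution on a real half-line.
\end{enumerate}

\subsection{Further directions}

Our results require $h$ to be small, whereas the simulations of \cite{PK} concern strongly discrete chains. It would be interesting to continue the multikinks to that regime and to study their stability. For $c\le c_*$ there are further resonant phonons, and Theorem \ref{thm:main} does not apply. The computations in \cite{ACR} suggest that no kinks exist where several phonons resonate.

\section{Details of the proof}

In this section we state the intermediate results and deduce Theorems \ref{thm:split} and \ref{thm:rec} from them.

\subsection{The four-dimensional system}

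Define
\[
Q[\phi](x)=\iint_{s,t\ge0,\ s+t\le1}\phi(x-s)\phi(x+t)\,ds\,dt-\frac{c^2}2\phi(x)^2.
\]
On the integrand, $\partial_x$ acts as $\partial_t-\partial_s$. Hence, for any smooth $u$,
\begin{equation}\label{eq:Q}
\partial_xQ[u']=-u'\,L_0(D)u.
\end{equation}
So $H=Q[u']-h^2(1-\cos u)$ is constant for solutions of \eqref{eq:main}. The next result is proved in Appendix \ref{app:red}.

\begin{proposition}\label{prop:red}
There is a function $\UU:\R^2\times\CC\to\R$, continuous also in $(c,h)$, with the following properties.
\begin{enumerate}
\item The function $\UU(X)-q-\Rp Z$ vanishes at $0$ and has Lipschitz constant $\OO(\eps^2)$. If $X$ solves \eqref{eq:sys}, then $u=\UU(X)$ is a smooth solution of \eqref{eq:main}, and
\[
|u'|\lesssim\eps^2|X|+|p|+|Z|,\qquad|u''|\lesssim\eps^2|X|+|Z|.
\]
\item Every bounded solution $u$ of \eqref{eq:main} comes from exactly one $X$. If $u\to2\pi m$ at one end, then $X\to2m\ee$ there. The solutions $-u$, $u+2\pi$ and $2\pi m-u(-x)$ correspond to $-X$, $X+2\ee$ and $\Psi_mX(-x)$, whether or not $u=\UU(X)$ is bounded.
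\item The quantity $G=2ah^{-2}H$ is a function of $X$, invariant under the flow and under these symmetries. It satisfies
\begin{align}
G&=p^2-\eps^2q^2-\gamma^2|Z|^2+G_1(X),\label{eq:G1}\\
G&=p^2-4\eps^2\sin^2(q/2)-\gamma^2|Z|^2+\OO\big(\eps(\eps^2q^2+p^2+|Z|^2)\big).\label{eq:G2}
\end{align}
Here $G_1(0)=0$, and $G_1$ has Lipschitz constant $\OO(\eps^2\varrho\min\{1,\varrho\})$ on $\{|X|\le\varrho\}$.
\item Let $U$ and $F$ be smooth bounded functions tending to $0$ at $-\infty$, such that $U'$ is even and $L(D)U=h^2g(U)-F$. Then system \eqref{eq:sys}, with $g(\UU(X))$ replaced by $g(U)-h^{-2}F$, has a solution $X^\aux$ which tends to $0$ at $-\infty$ and satisfies
\[
|U-\UU(X^\aux)|\lesssim\sup|F|,\qquad q^\aux(0)=\mu U(0),\qquad\Rp Z^\aux(0)=\nu U(0).
\]
\end{enumerate}
\end{proposition}

\subsection{The outer scale}

By \eqref{eq:G2}, if $G=0$ and $|q|\le\pi\mu$, then
\begin{equation}\label{eq:p}
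p^2=\big(4\eps^2\sin^2(q/2)+\gamma^2|Z|^2\big)(1+\OO(\eps)).
\end{equation}
By periodicity, $p$ vanishes on $\{G=0\}$ only at the equilibria $2m\ee$. Hence \emph{$p$ has a fixed sign on every nonconstant orbit with $G=0$}. By symmetry it is enough to study such orbits in the cell
\[
\cC=\{X:\ G(X)=0,\ 0\le q\le\pi\mu,\ p>0\}.
\]
The next two results are proved in Section \ref{sec:outer}.

\begin{proposition}\label{prop:uns}
System \eqref{eq:sys} has a solution $X^\uns$, continuous in $(c,h)$, which lies in $\cC$ for $x\le0$, tends to $0$ exponentially at $-\infty$, and has $q^\uns(0)=\pi\mu$. For $x\le0$, the function $u^\uns=\UU(X^\uns)$ satisfies
\[
|u^\uns-u_0|\lesssim\eps,\qquad|u^\uns|\lesssim e^{\eps x/2}.
\]
This part of the orbit is a graph $X_*(q)=(q,p_*(q),Z_*(q))$, with $p_*\asymp\eps q$, $|Z_*|\lesssim\eps^2q^3$ and $|dZ_*/dq|\lesssim\eps^2q^2$.
\end{proposition}

We set $X_*(0)=0$, and for $X\in\cC$ we put $\zeta=Z-Z_*(q)$.

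\begin{proposition}\label{prop:pass}
On $\cC$ we have $|p-p_*(q)|\lesssim|\zeta|$. If an orbit lies in $\cC$ at times $x'$ and $x''$, then
\begin{equation}\label{eq:zeta}
\zeta(x'')=\zeta(x')e^{-i\omega(x''-x')}(1+\OO(\eps)).
\end{equation}
If $|\zeta|=r\in(0,\eps^2]$ at one of its points, then the orbit crosses $\cC$ from $q=0$ to $q=\pi\mu$ in time
\begin{equation}\label{eq:T}
\frac1\eps\log\frac{8\eps}{\gamma r}+\OO(|\log\eps|).
\end{equation}
\end{proposition}

These results give the first part of Theorem \ref{thm:split}. Indeed, a nonzero solution tending to $0$ at $-\infty$ has $G=0$. After a possible change of sign it has $p>0$, so it lies in $\cC$ for $x$ near $-\infty$. There $\zeta\to0$, and \eqref{eq:zeta} forces $\zeta=0$. Hence $X=X_*(q)$.

\subsection{The auxiliary solution and the inner scale}

Differentiate \eqref{eq:main} and use $H=0$ to eliminate $\cos u$. The result is a cubic equation for $\phi=u'$,
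\begin{equation}\label{eq:cubic}
L(D)\phi=\phi\,Q[\phi].
\end{equation}
Write $\phi(x)=\int f(k)e^{ikx}dk$, and call $f$ the Fourier transform of $\phi$. By \eqref{eq:Q}, the symmetric symbol of the quadratic form $Q$ is
\[
K(k_1,k_2)=\frac{L_0(k_1)/k_1+L_0(k_2)/k_2}{2(k_1+k_2)}.
\]
So the Fourier transform of $\phi\,Q[\phi]$ is $\NN[f,f,f]$, where
\begin{gather*}
\NN[f_1,f_2,f_3](k)=\iint_{k_1+k_2+k_3=k}M\,f_1(k_1)f_2(k_2)f_3(k_3)\,dk_1dk_2,\\
M=\tfrac13\big(K(k_1,k_2)+K(k_1,k_3)+K(k_2,k_3)\big).
\end{gather*}
Since $L_0(k)/k$ is odd and entire, $M$ is even and entire. Its value at the origin is $m_0/2$, where $m_0=1-c^2$.

The Fourier transform of $u_0'=2\eps\sech(\eps x)$ is $\psi(k)=\sech(yk)$. It satisfies
\begin{equation}\label{eq:psi}
(k^2+\eps^2)\psi=\tfrac12\psi*\psi*\psi.
\end{equation}
Fix a smooth function $\chi_0:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
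\begin{gather*}
\chi(k)=\chi_0\big((k_0-|k|)/\eps\big),\qquad I=[-k_0+\eps,k_0-\eps],\qquad\lk=\eps+|k|,\\
\Gamma(k)=1+\eps^{-1}\max\{|k|-k_0,0\},\qquad[f]=|f|+\eps|f'|+\eps^2|f''|.
\end{gather*}
In Section \ref{sec:aux} we solve \eqref{eq:cubic} with the resonance cut off.

\begin{theorem}\label{thm:aux}
There is a real even function $f\in C^2(\R)$, supported in $I$, such that
\begin{equation}\label{eq:aux}
Lf=\chi W,\qquad W=\NN[f,f,f].
\end{equation}
It satisfies
\begin{equation}\label{eq:auxbounds}
[f-\chi\psi]\lesssim\frac{\lk^{3/2}}{k_0-|k|}e^{-y|k|}\ \text{ on }I,\qquad[W]\lesssim\Gamma(k)^3e^{-y|k|}\ \text{ on }\R.
\end{equation}
\end{theorem}

Multiplying $f$ by $e^{yk}$ moves the origin of $x$ to the singularity $-iy$. Formally letting $h\to0$ then gives the \emph{inner equation}
\begin{equation}\label{eq:inner}
L_0(k)\rho(k)=\iint_{\DD_k}M\,\rho(k_1)\rho(k_2)\rho(k_3)\,dk_1dk_2,\qquad0<k<k_0,
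\end{equation}
where $\DD_k=\{k_1+k_2+k_3=k,\ k_j\ge0\}$. This limit is justified in Section \ref{sec:inner}.

\begin{theorem}\label{thm:inner}
Equation \eqref{eq:inner} has a unique solution $\rho\in C[0,k_0)$ with $\rho(k)=2+\OO(k^{3/2})$ as $k\to0$. The integral
\[
\Theta(c)=\iint_{\DD_{k_0}}M\,\rho(k_1)\rho(k_2)\rho(k_3)\,dk_1dk_2
\]
converges absolutely and is continuous in $c$. Moreover, $e^{yk_0}W(k_0)\to\Theta(c)$ as $h\to0$, uniformly on $J$.
\end{theorem}

The sign of this constant is determined in Appendix \ref{app:pos}.

\begin{proposition}\label{prop:pos}
We have $\Theta(c)>0$.
\end{proposition}

\subsection{The asymptotic formula}

The last ingredient is proved in Section \ref{sec:diff}.

\begin{proposition}\label{prop:diff}
The number $S$ defined in \eqref{eq:S} satisfies
\[
S=\frac{4\pi W(k_0)}{k_0L_0'(k_0)}+\OO(\eps e^{-yk_0}).
\]
\end{proposition}

By \eqref{eq:roots}, $yk_0=\pi k_0\sqrt{1-c^2}/(2h)+\OO(h)$. So Theorem \ref{thm:inner} and Propositions \ref{prop:pos} and \ref{prop:diff} give \eqref{eq:S}, and Theorem \ref{thm:split} is proved.

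\begin{proof}[Proof of Theorem \ref{thm:rec}]
At time $-x_{2j-1}$, the solution $\Psi_jX^\uns(-x)$ lies in $\cC$, with $q=\pi\mu$ and $\zeta=-S\overline{\alpha_j}$. By \eqref{eq:S}, this value of $\zeta$ is nonzero and exponentially small. By Proposition \ref{prop:pass}, the solution has $q=0$ at an earlier time $-x_{2j}$, where $\zeta=-S\overline{\beta_j}$. Formulas \eqref{eq:zeta} and \eqref{eq:T} give the first relation and the case $m=2j-1$ of the third.

Next, at time $x_{2j}$ the solution $X^\uns-2j\ee$ lies in $\cC$, with $q=0$ and $\zeta=S\beta_j$. It reaches $q=\pi\mu$ at a time $x_{2j+1}$, where $\zeta=S(\alpha_{j+1}-1)$. Since $\log|\beta_j|=\log|\alpha_j|+\OO(\eps)$, the remaining relations follow in the same way.
\end{proof}

\subsection{Notation and preliminaries}

On the plane $k_1+k_2+k_3=k$ we write
\[
\tau=|k_1|+|k_2|+|k_3|-|k|\ge0,\qquad\ell=\lk+\tau,\qquad\ell_j=\ell-|k_j|.
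\]
For instance, $\ell_3=\eps+|k_1|+|k_2|$. The measure $dk_1dk_2$ is invariant under permutations of $(k_1,k_2,k_3)$, and we omit it. For a parameter $\kappa\in[1,1/(2\eps)]$ we use the weight
\[
E(k)=\frac{k_0}{k_0-|k|}e^{(\kappa-y)|k|},\qquad k\in I.
\]
Note that $y-\kappa\ge1/\eps$. Until $\kappa$ is fixed, all constants are independent of it.

\begin{lemma}\label{lem:conv}
The following estimates hold.
\begin{enumerate}
\item For $0\le s\le5$, we have $\iint\ell^{s+1}\ell_j^{-1}e^{-\tau/(2\eps)}\lesssim\lk^{s+2}$.
\item If $k_1,k_2,k_3\in I$, then $\ell_j\le(1+\Gamma(k)+\tau/\eps)(k_0-|k_j|)$, and
\[
E(k_1)E(k_2)E(k_3)\lesssim\Gamma(k)^3e^{(\kappa-y)|k|}e^{-\tau/(2\eps)}\sum_j\frac\ell{\ell_j}.
\]
\item If $k\ge0$, then $\{\tau=0\}=\DD_k$, and $\{0<\tau\le t\}$ has area $\OO(t(k+t))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $j=3$. Where $n\eps\le\tau<(n+1)\eps$, we have $|k_1|+|k_2|\le\ell\le(n+2)\lk$. This set contributes $\OO(e^{-n/2}(n+2)^{s+2}\lk^{s+2})$, and we sum over $n\ge0$.

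(2) The first bound follows from $\ell_j=\eps+\tau+(|k|-k_0)+(k_0-|k_j|)$ and $k_0-|k_j|\ge\eps$. It gives
\[
\frac{k_0}{k_0-|k_j|}=1+\frac{|k_j|}{k_0-|k_j|}\le\Big(1+\Gamma+\frac\tau\eps\Big)\frac\ell{\ell_j}.
\]
We have $\ell/\ell_j\le2$ for the two indices with the smallest $|k_j|$. The product of the three exponentials is at most $e^{(\kappa-y)|k|}e^{-\tau/\eps}$, and half of the decay in $\tau$ absorbs the powers of $\tau/\eps$.

(3) Here $\tau$ is twice the sum of the negative parts of the $k_j$. So $\{\tau\le t\}$ lies in the triangle $\{k_j\ge-t/2\}$, of area $\frac12(k+\frac32t)^2$, while $\DD_k$ has area $\frac12k^2$.
\end{proof}

\section{The orbits on the zero level of the first integral}\label{sec:outer}

By \eqref{eq:p}, on $\cC$ we have
\begin{equation}\label{eq:plow}
p\asymp\eps q+|Z|,\qquad\text{and so}\qquad p\gtrsim\eps|X|.
\end{equation}

\subsection{Proof of Proposition \ref{prop:uns}}

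The linear part of \eqref{eq:sys} has eigenvalues $\pm\eps$ and $\pm i\omega$. The nonlinear part has Lipschitz constant $\OO(\varrho)$ on $\{|X|\le\varrho\}$. The usual Lyapunov--Perron contraction therefore gives a solution $X^\uns$, continuous in $(c,h)$, which is asymptotic at $-\infty$ to a positive multiple of $e^{\eps x}(1,\eps,0)$. It lies in $\cC$ for $x$ near $-\infty$. By \eqref{eq:plow} it reaches $q=\pi\mu$ transversally, and we let this happen at $x=0$.

Let $x\le0$ and put $\fg=g(u^\uns)$. Since $|\fg|\lesssim|X|$, \eqref{eq:sys} and \eqref{eq:plow} give $\big|d|Z|/dq\big|\lesssim\eps$. Hence $|Z|\lesssim\eps q$, $p\asymp\eps q$ and $|X|\lesssim q$. It follows that
\[
\int_{-\infty}^xq^3\,dt\lesssim\frac{q(x)^3}\eps,\qquad|\fg|\lesssim q^3,\qquad|\fg'|\lesssim\eps q^3,
\]
where we used Proposition \ref{prop:red}(1). Integrating by parts,
\[
Z(x)=\frac{ib}\omega\int_{-\infty}^xe^{-i\omega(x-t)}\fg\,dt=\nu\fg(x)-\nu\int_{-\infty}^xe^{-i\omega(x-t)}\fg'\,dt=\OO(\eps^2q^3).
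\]
Now Proposition \ref{prop:red}(1) gives $|(u^\uns)''|\lesssim\eps^2q$, so $|\fg''|\lesssim\eps^2q^3$. The last identity also holds with $(Z,\fg)$ replaced by $(Z',\fg')$. Thus $|Z'|\lesssim\eps^3q^3$, and $|dZ_*/dq|\lesssim\eps^2q^2$.

Finally, \eqref{eq:p} becomes $q'=2\eps\sin(q/2)(1+\OO(\eps))$. Hence
\[
\log\tan(q/4)=\eps x(1+\OO(\eps))+\OO(\eps^2).
\]
Since $u^\uns=q(1+\OO(\eps^2))$, the bounds on $u^\uns$ follow. \qed

\subsection{Proof of Proposition \ref{prop:pass}}

Let $X\in\cC$. We have $G(X)=G(X_*(q))=0$ and $|X_*(q)|\lesssim|X|$. So \eqref{eq:G1} gives
\[
|p-p_*|(p+p_*)\lesssim(|Z|+|Z_*|)|\zeta|+\eps^2|X|\big(|p-p_*|+|\zeta|\big).
\]
By \eqref{eq:plow}, $p+p_*\gtrsim|Z|+|Z_*|+\eps|X|$. Hence $|p-p_*|\lesssim|\zeta|$. As $|g'(u)|\le|u|$, along an orbit in $\cC$ we get
\begin{align*}
\zeta'+i\omega\zeta&=\frac{ib}\omega\big(g(\UU(X))-g(\UU(X_*))\big)-\frac{dZ_*}{dq}(p-p_*)\\
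&=\OO(\eps^2|X|\,|\zeta|).
\end{align*}
By \eqref{eq:plow}, $\int\eps^2|X|\,dx=\int\eps^2|X|p^{-1}dq\lesssim\eps$. This proves \eqref{eq:zeta}.

Suppose that $|\zeta|=r\in(0,\eps^2]$ at one point. As long as the orbit is in $\cC$, we have $|Z|=r(1+\OO(\eps))+\OO(\eps^2q^3)$. Put
\[
P(q)=\big(4\eps^2\sin^2(q/2)+\gamma^2r^2\big)^{1/2}\asymp\eps q+r.
\]
By \eqref{eq:p}, $p=P(1+\OO(\eps))$. So the orbit crosses the whole cell, in time $\int_0^{\pi\mu}p^{-1}dq$.

For $q\ge\eps$ we use $|p^{-1}-P^{-1}|\lesssim1/q$, whose integral is $\OO(|\log\eps|)$. For $q\le\eps$ we use \eqref{eq:G1} with $|G_1|\lesssim\eps^2(q+r)^3$. It gives $|p^2-P^2|\lesssim\eps r^2+\eps^2q^3$, and so
\[
\int_0^\eps|p^{-1}-P^{-1}|\,dq\lesssim\int_0^\eps\frac{\eps r^2+\eps^2q^3}{(\eps q+r)^3}\,dq\lesssim1.
\]
Let $\delta=\gamma r/(2\eps)\lesssim\eps$. The classical expansion of the complete elliptic integral gives
\[
\int_0^{\pi\mu}\frac{dq}P=\frac1\eps\int_0^{\pi/2}\frac{dt}{\sqrt{\sin^2t+\delta^2}}+\OO(\eps)=\frac1\eps\Big(\log\frac4\delta+\OO(\delta)\Big)+\OO(\eps).
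\]
This proves \eqref{eq:T}. \qed

\section{An auxiliary solution}\label{sec:aux}

This section contains the proof of Theorem \ref{thm:aux}.

\subsection{The fixed point approach}

Let $w=\lk^{3/2}E$. For real even functions supported in $I$, of class $C^0$ and $C^2$ respectively, we use the norms
\[
\|d\|_0=\sup_I|d|/w,\qquad\|d\|=\sup_I\,[d]/w.
\]
Put $f_0=\chi\psi$, $\BB=\chi L^{-1}\NN$ and $\TT d=3\BB[f_0,f_0,d]$. With $f=f_0+d$, equation \eqref{eq:aux} becomes
\begin{equation}\label{eq:fix}
(1-\TT)d=d_0+3\BB[f_0,d,d]+\BB[d,d,d],\qquad d_0=\BB[f_0,f_0,f_0]-f_0.
\end{equation}
On $I$ we have $L\gtrsim\lk^2(k_0-|k|)\gtrsim\eps\lk\gtrsim\eps|L'|+\eps^2|L''|$. Hence
\begin{equation}\label{eq:Linv}
[\chi/L]\lesssim1/L\lesssim\lk^{-2}(k_0-|k|)^{-1}.
\end{equation}
Let $f_1,f_2,f_3$ be supported in $I$. Suppose that $[f_1]\le\lk^{s_1}E$ and $|f_j|\le\lk^{s_j}E$ for $j=2,3$, where $s_j\in\{0,\frac32\}$, and put $s=s_1+s_2+s_3$. If we integrate in $(k_2,k_3)$, derivatives in $k$ fall only on $M$ and $f_1$. Lemma \ref{lem:conv} and \eqref{eq:Linv} then give
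\begin{equation}\label{eq:tri}
\big[\NN[f_1,f_2,f_3]\big]\lesssim\Gamma^3\lk^{s+2}e^{(\kappa-y)|k|},\qquad\big[\BB[f_1,f_2,f_3]\big]\lesssim\lk^sE.
\end{equation}
Since $[f_0]\lesssim E$, we obtain
\begin{equation}\label{eq:tri2}
\begin{gathered}
\|\TT d\|\lesssim\|d\|_0,\qquad\|\BB[f_0,d_1,d_2]\|\lesssim\|d_1\|\|d_2\|,\\
\|\BB[d_1,d_2,d_3]\|\lesssim\|d_1\|\|d_2\|\|d_3\|.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:d0}
We have $\|d_0\|\lesssim\kappa^{-1/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:psi}, $d_0$ is the product of $\chi/L$ and the function
\[
\iint\Big(M\prod_j\chi(k_j)-\frac{m_0}2\Big)\prod_j\psi(k_j)-\big(L-m_0(k^2+\eps^2)\big)\psi.
\]
The first bracket is $\OO(\ell^2)$ on the whole plane, and the second is $\OO(\lk^4)$ on $I$. The same bounds hold after applying $\eps\partial_{k_1}$, respectively $\eps\partial_k$, once or twice. By Lemma \ref{lem:conv}(1) and \eqref{eq:Linv}, $[d_0]\lesssim\lk^2e^{-\kappa|k|}E$. It remains to note that $\lk^{1/2}e^{-\kappa|k|}\lesssim\kappa^{-1/2}$.
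\end{proof}

\subsection{The linear operator}

The operator $\TT$ is not small, but it contracts away from the origin.

\begin{lemma}\label{lem:T}
There are $A,\kappa_0\ge1$ such that, for $\kappa\ge\kappa_0$, $k\in I$ and $|k|\ge A\eps$,
\[
|\TT d(k)|\le\tfrac34w(k)\|d\|_0.
\]
\end{lemma}

\begin{proof}
Let $k>0$ and $\|d\|_0=1$. Since $|f_0(k)|\le2e^{-y|k|}$,
\[
\frac{|\TT d(k)|}{w(k)}\le\frac{12}{L(k)}\iint_{k_j\in I}|M|\,e^{-\kappa(|k_1|+|k_2|)}e^{-\tau/\eps}\,\frac{\langle k_3\rangle^{3/2}}{\lk^{3/2}}\,\frac{k_0-k}{k_0-|k_3|}.
\]
First let $A\eps\le k\le\delta$, with $\delta$ small. Then $L\ge m_0k^2(1-\OO(\delta^2))$. On $\DD_k$ the last quotient is at most $1$, and $M=m_0/2+\OO(\delta^2)$. Also,
\[
\iint_{\DD_k}\langle k_3\rangle^{3/2}=\int_0^k(k-t)(\eps+t)^{3/2}dt\le\frac4{35}\lk^{7/2}.
\]
So $\DD_k$ contributes at most $\frac{24}{35}+\OO(\delta^2+A^{-1})$. Outside $\DD_k$ we use $|k_3|\le k+\tau$, which bounds the integrand by a multiple of $(1+\tau/\eps)^{5/2}e^{-\tau/\eps}$. By Lemma \ref{lem:conv}(3), this region contributes $\OO(\eps/k)=\OO(A^{-1})$. We fix $\delta$ and $A$ so that the total is at most $\frac34$.

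Now let $k\ge\delta$. By \eqref{eq:Linv} and the first bound in Lemma \ref{lem:conv}(2),
\[
\frac{|\TT d(k)|}{w(k)}\lesssim\delta^{-7/2}\iint\frac{e^{-\kappa(|k_1|+|k_2|)}}{|k_1|+|k_2|}\lesssim\frac{\delta^{-7/2}}\kappa.
\]
This is at most $\frac34$ if $\kappa_0$ is large.
\end{proof}

\begin{lemma}\label{lem:inv}
For $\kappa\in[\kappa_0,1/(2\eps)]$, the operator $1-\TT$ is invertible, and its inverse is $\OO(1)$ in the norm $\|\cdot\|$.
\end{lemma}

\begin{proof}
We first show that $\|d\|_0\lesssim\|(1-\TT)d\|_0$. Otherwise there are parameters $h_n\to0$, $c_n\to c$, $\kappa_n$ and functions $d_n$, $n\ge1$, with $\|d_n\|_0=1$ and $\|(1-\TT)d_n\|_0\to0$. By Lemma \ref{lem:T}, for large $n$ the maximum of $|d_n|/w$ is attained in $|k|\le A\eps_n$.

Put $\tilde d_n(\theta)=\eps_n^{-3/2}d_n(\eps_n\theta)$. Since $k_0/(k_0-|k|)\le1+|k|/\eps$ on $I$, we have $|\tilde d_n|\le(1+|\theta|)^{5/2}e^{-|\theta|}$. By \eqref{eq:tri2}, the functions $\TT d_n$, rescaled in the same way, are bounded in $C^1$. So a subsequence of $\tilde d_n$ converges locally uniformly to an even function $\tilde d\ne0$. By dominated convergence,
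\[
(1+\theta^2)\tilde d=\tfrac32\,\tilde\psi*\tilde\psi*\tilde d,\qquad\tilde\psi(\theta)=\sech(\pi\theta/2).
\]
Thus $\tilde d$ is the Fourier transform of a nonzero even $L^2$ solution of $-v''+v=6\sech^2(\xi)\,v$. This is impossible, because the $L^2$ solutions are the multiples of the odd function $(\sech\xi)'$.

By \eqref{eq:tri2}, $\TT$ is compact for the norm $\|\cdot\|_0$. So $1-\TT$ is invertible for that norm. Finally, $\|d\|\le\|(1-\TT)d\|+\|\TT d\|\lesssim\|(1-\TT)d\|$.
\end{proof}

\subsection{The contraction mapping}

Apply $(1-\TT)^{-1}$ to \eqref{eq:fix}. By \eqref{eq:tri2} and Lemmas \ref{lem:d0} and \ref{lem:inv}, the resulting map is a contraction of a ball $\|d\|\le C\kappa^{-1/2}$, provided that $\kappa$ is large. We fix such a $\kappa$, independent of $h$. The fixed point satisfies the first bound in \eqref{eq:auxbounds}, and in particular $[f]\lesssim E$. Since $W$ is supported in $|k|\le3k_0$, the second bound follows from \eqref{eq:tri} with $s=0$. This proves Theorem \ref{thm:aux}. \qed

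\section{The inner equation}\label{sec:inner}

The proof of Theorem \ref{thm:inner} is based on a uniqueness lemma.

\begin{lemma}\label{lem:uniq}
Let $\Omega,B\ge0$ be measurable and locally bounded on $[0,k_0)$, with $\Omega=\OO(k^{3/2})$ and $B=2+\OO(k^{3/2})$ as $k\to0$. If
\[
L_0(k)\Omega(k)\le3\iint_{\DD_k}|M|\,B(k_1)B(k_2)\Omega(k_3),\qquad0<k<k_0,
\]
then $\Omega=0$ on $(0,k_0)$.
\end{lemma}

\begin{proof}
Let $C_\delta=\sup_{0<k\le\delta}k^{-3/2}\Omega(k)$. The computation in Lemma \ref{lem:T} gives $C_\delta\le(\frac{24}{35}+o(1))C_\delta$ as $\delta\to0$. So $\Omega=0$ on some interval $(0,\delta]$. On compact subsets of $[\delta,k_0)$ we have $\Omega(k)\le C\int_0^k\Omega$, and Gronwall's lemma applies.
\end{proof}

Applied to the difference of two solutions, the lemma gives the uniqueness in Theorem \ref{thm:inner}. We obtain existence together with convergence.

Put $\rho_h(k)=e^{yk}f(k)$. By Lemma \ref{lem:conv}(2), for $0\le k\le k_0$ the integrand of $e^{yk}W(k)$ is bounded by a multiple of $e^{-\tau/(2\eps)}\sum_j\ell_j^{-1}$. The integral of $\ell_j^{-1}$ over a set of area $t$ is $\OO(\sqrt t)$. Hence, by Lemma \ref{lem:conv}(3),
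\begin{equation}\label{eq:match}
e^{yk}W(k)=\iint_{\DD_k}M\,\rho_h(k_1)\rho_h(k_2)\rho_h(k_3)+\OO(\sqrt\eps),\qquad0\le k\le k_0.
\end{equation}

Take any sequence $(c_n,h_n)\to(c,0)$ with $c_n\in J$, and write $\rho_n$ for the corresponding functions. Let $k_0$, $L_0$ and $M$ now refer to the limit $c$. By \eqref{eq:auxbounds}, on each compact subset of $[0,k_0)$ the $\rho_n$ are uniformly bounded for large $n$, and
\begin{equation}\label{eq:rhobound}
\limsup_{n\to\infty}|\rho_n(k)-2|\le\frac{Ck^{3/2}}{k_0-k},\qquad0<k<k_0.
\end{equation}
By \eqref{eq:aux} and \eqref{eq:match}, $\rho_n$ satisfies \eqref{eq:inner} at each fixed $k\in(0,k_0)$, up to an error that tends to zero. By Fatou's lemma for upper limits, Lemma \ref{lem:uniq} applies to
\[
\Omega(k)=\limsup_{n,m\to\infty}|\rho_n(k)-\rho_m(k)|,\qquad B(k)=2+\frac{Ck^{3/2}}{k_0-k}.
\]
So $\rho_n$ converges pointwise on $(0,k_0)$ to a solution $\rho$ of \eqref{eq:inner}. The equation shows that $\rho$ is continuous. By \eqref{eq:rhobound}, $\rho=2+\OO(k^{3/2})$ at the origin and $|\rho|\lesssim(k_0-k)^{-1}$. The last bound makes the integral defining $\Theta$ absolutely convergent, since $k_0-k_3=k_1+k_2$ on $\DD_{k_0}$.

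It remains to pass to the limit in \eqref{eq:match} at $k=k_0(c_n)$. For large $n$, the part of the triangle where some $k_j>k_0-\delta$ has area $\OO(\delta^2)$. It therefore contributes $\OO(\delta)$, and the same holds for $\Theta$. On $[0,k_0-\delta]$, the $\rho_n$ converge to $\rho$ boundedly and in $L^1$. So the remaining part of the integral converges, locally uniformly in $k$, to a continuous function of $k$. Letting $n\to\infty$ and then $\delta\to0$ shows that $e^{yk_0}W(k_0)$ tends to $\Theta(c)$ along the sequence.

Since this holds for every sequence $(c_n,h_n)\to(c,0)$, the function $\Theta$ is continuous and the convergence is uniform on $J$. \qed

\section{The difference between the unstable orbit and the auxiliary solution}\label{sec:diff}

We now prove Proposition \ref{prop:diff}. Put $\lambda=e^{-yk_0}$ and $\vartheta(x)=(1+\eps|x|)^{-1}$.

\subsection{The auxiliary solution as an approximate kink}

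For $j=0,1,2,3$, define the real smooth functions
\[
\phi(x)=\int f\,e^{ikx}dk,\qquad U(x)=\int_{-\infty}^x\phi,\qquad\eta_j(x)=\int\frac{(1-\chi)W}{(ik)^j}e^{ikx}dk.
\]
Then $\phi$ and $\eta_0$ are even, $\eta_1$ is odd, and $\eta_{j+1}'=\eta_j$. Equation \eqref{eq:aux} reads
\begin{equation}\label{eq:phi}
L(D)\phi=\phi\,Q[\phi]-\eta_0.
\end{equation}
A function with Fourier transform $d$ is bounded by $2\vartheta^2\int[d]\,dk$. So \eqref{eq:auxbounds} gives
\[
|\phi-u_0'|\lesssim\eps^{5/2}\vartheta^2,\qquad|\phi|\lesssim\eps\vartheta^2,\qquad|\phi'|\lesssim\eps^2\vartheta^2,\qquad|\eta_j|\lesssim\eps\lambda\vartheta^2.
\]
In particular $|U-u_0|\lesssim\eps^{3/2}$ on $\R$, and $|U|\lesssim\vartheta$ for $x\le0$.

To return to \eqref{eq:main}, consider $\mathcal E=h^2-Q[\phi]-iL_0(D)U$. By \eqref{eq:Q} and \eqref{eq:phi}, $\mathcal E'=i\phi\,\mathcal E+i\eta_0$. Also $\mathcal E\to h^2$ at $-\infty$. Hence
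\[
\mathcal E(x)=h^2e^{iU(x)}+i\int_{-\infty}^xe^{i(U(x)-U(t))}\eta_0(t)\,dt.
\]
The imaginary part of this identity is
\begin{equation}\label{eq:U}
L_0(D)U+h^2\sin U=-F,\qquad F(x)=\int_{-\infty}^x\cos\big(U(x)-U(t)\big)\eta_0(t)\,dt.
\end{equation}
Two integrations by parts give $|F-\eta_1|\le\int_{-\infty}^x(|\phi'|+\phi^2)|\eta_2|\,dt$. Therefore
\begin{equation}\label{eq:F}
|F|\lesssim\eps\lambda\ \text{ on }\R,\qquad|F-\eta_1|\lesssim\eps^2\lambda\vartheta^2\ \text{ for }x\le0.
\end{equation}
The functions $L_0(D)U$ and $\eta_1$ are odd. Evaluating \eqref{eq:U} at $x=0$ thus gives $|\sin U(0)|\lesssim\lambda$. Since $u_0(0)=\pi$,
\begin{equation}\label{eq:U0}
U(0)=\pi+\OO(\lambda).
\end{equation}

\subsection{The comparison}

Let $X^\aux$ be given by Proposition \ref{prop:red}(4). We work on $(-\infty,0]$, where $\|\cdot\|_\infty$ denotes the supremum norm. Put
\[
\Delta X=(\Delta q,\Delta p,\Delta Z)=X^\uns-X^\aux,\qquad v=u^\uns-U.
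\]
The function $\Delta X$ tends to $0$ at $-\infty$, so it is bounded. By Proposition \ref{prop:red} and \eqref{eq:F},
\begin{equation}\label{eq:v}
v=\Delta q+\Rp\Delta Z+\OO(\eps^2|\Delta X|+\eps\lambda).
\end{equation}
Write $g(u^\uns)-g(U)=Vv$, with $V=\int_0^1(1-\cos(U+tv))\,dt$. By Proposition \ref{prop:uns},
\[
|V|\lesssim\vartheta^2,\qquad V=2\sech^2(\eps x)+\OO(\eps).
\]
Subtracting the two systems, we find
\begin{align}
\Delta q''&=\eps^2\Delta q-aVv-ah^{-2}F,\label{eq:dq}\\
\Delta Z(x)&=\frac{ib}\omega\int_{-\infty}^xe^{-i\omega(x-t)}\big(Vv+h^{-2}F\big)\,dt.\label{eq:dZ}
\end{align}
Equations \eqref{eq:v} and \eqref{eq:dZ} give $\|\Delta Z\|_\infty\lesssim\lambda+\eps\|\Delta X\|_\infty$.

In \eqref{eq:dq} we remove the oscillatory part of $F$ by setting $\tilde q=\Delta q+ah^{-2}\eta_3$. In the variable $\xi=\eps x$, the bounds above give
\[
\partial_\xi^2\tilde q-(1-2\sech^2\xi)\,\tilde q=\OO\big(\lambda+\eps\|\Delta X\|_\infty\big).
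\]
Moreover $\tilde q(0)=\OO(\lambda)$, because $\Delta q(0)=\mu(\pi-U(0))$. The homogeneous equation has the solutions $\sech\xi$, which decays at $-\infty$, and $\sinh\xi+\xi\sech\xi$, which vanishes at $0$. So its Dirichlet Green function on $(-\infty,0]$ is $\OO(e^{-|\xi-\xi'|})$, and so is its derivative in $\xi$. Hence
\[
\|\tilde q\|_\infty+\|\partial_\xi\tilde q\|_\infty\lesssim\lambda+\eps\|\Delta X\|_\infty.
\]
Altogether $\|\Delta X\|_\infty\lesssim\lambda+\eps\|\Delta X\|_\infty$. Thus $\|\Delta X\|_\infty$ and $\|v\|_\infty$ are $\OO(\lambda)$.

We insert this bound and \eqref{eq:F} in \eqref{eq:dZ} at $x=0$, and obtain
\[
\Rp\Delta Z(0)=-\frac b{\omega h^2}\int_{-\infty}^0\eta_1(t)\sin\omega t\,dt+\OO(\eps\lambda).
\]
Since $\eta_1$ is odd and $\chi(\omega)=0$, the integral equals
\[
\frac1{2\omega}\int_\R\eta_0(t)\cos\omega t\,dt=\frac{\pi W(\omega)}\omega.
\]
By Proposition \ref{prop:red}(4), \eqref{eq:U0} and the definition of $b$,
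\[
S=2\Rp\Delta Z(0)+2\nu(U(0)-\pi)=\frac{4\pi W(\omega)}{\omega L'(\omega)}+\OO(\eps\lambda).
\]
Finally, $\omega-k_0=\OO(\eps^2)$, and $|W'|\lesssim\lambda/\eps$ between $k_0$ and $\omega$ by \eqref{eq:auxbounds}. So we may replace $\omega$ by $k_0$. \qed

\appendix

\section{Proof of Proposition \ref{prop:red}}\label{app:red}

\subsection{The linear equation}

Choose $\sigma>0$ such that, for all $c\in J$, the only zeros of $L_0$ in $|\Ip k|\le3\sigma$ are $0$ and $\pm k_0$. This is possible because $J$ is compact and $|L_0|\asymp|k|^2$ for large $k$ in any horizontal strip. By Rouch\'e's theorem, the only zeros of $L$ in this strip are $\pm i\eps$ and $\pm\omega$. The definitions of $a$ and $b$ match the residues, so we can write
\begin{equation}\label{eq:pf}
\frac{h^2}{L(k)}=\frac a{k^2+\eps^2}+\frac b{\omega^2-k^2}+\int R(x)e^{-ikx}dx,
\end{equation}
where the last term is holomorphic in the strip. It decays at infinity and is $\OO(\eps^2/(1+|k|^2))$ on the boundary lines. Shifting the contour gives $|R(x)|\lesssim\eps^2e^{-3\sigma|x|}$. The kernel $R$ is real and even.

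Let $\XX_s$ be the space of real continuous functions with finite norm $\sup e^{-s|x|}|u(x)|$. We claim that $u,\fg\in\XX_\sigma$ satisfy $L(D)u=h^2\fg$ if and only if there is $X=(q,p,Z)$ with
\begin{equation}\label{eq:lin}
\begin{gathered}
q'=p,\qquad p'=\eps^2q-a\fg,\qquad Z'=-i\omega Z+\frac{ib}\omega\fg,\\
u=q+\Rp Z+R*\fg.
\end{gathered}
\end{equation}

Suppose that \eqref{eq:lin} holds. Then $(D^2+\eps^2)q=a\fg$ and $(\omega^2-D^2)\Rp Z=b\fg$. By the Paley--Wiener theorem, $L/(k^2+\eps^2)$ and $L/(\omega^2-k^2)$ are symbols of convolutions with compactly supported distributions. Multiplying \eqref{eq:pf} by $L$ therefore gives $L(D)u=h^2\fg$.

For the converse we subtract a particular solution of \eqref{eq:lin}, and so assume that $\fg=0$. The function $(k^2+\eps^2)(\omega^2-k^2)/L(k)$ is holomorphic and polynomially bounded in the strip. The corresponding multiplier maps test functions to functions which decay like $e^{-3\sigma|x|}$, together with their derivatives. Testing $L(D)u=0$ against these gives $(D^2+\eps^2)(\omega^2-D^2)u=0$. This proves the claim.

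With $X(0)=X_0=(q_0,p_0,Z_0)$, system \eqref{eq:lin} is equivalent to $u=u_{X_0}+\GG\fg$, where
\begin{align*}
u_{X_0}(x)&=q_0\cosh\eps x+p_0\,\eps^{-1}\sinh\eps x+\Rp(Z_0e^{-i\omega x}),\\
\GG\fg(x)&=\int_0^x\Big(\frac b\omega\sin\omega(x-t)-\frac a\eps\sinh\eps(x-t)\Big)\fg(t)\,dt+R*\fg(x).
\end{align*}
The operator $\GG$ has norm $\OO(\eps^2)$ on $\XX_\sigma$ and on $\XX_{2\sigma}$. The linear map $X_0\mapsto u_{X_0}\in\XX_\sigma$ is injective and has norm $\OO(1)$. So $X$ is determined by $(u,\fg)$, and $X(0)$ depends continuously on $(u,\fg)\in\XX_\sigma^2$.

The correspondence $(u,\fg)\mapsto X$ is linear and commutes with translations. It sends the constant pair $(\pi,\pi)$ to $\ee$, by \eqref{eq:pf} at $k=0$. It sends $-(u,\fg)(-x)$ to $\Psi_0X(-x)$.

\subsection{The nonlinear equation}

Since $|g'|\le2$, the map $u\mapsto u_{X_0}+\GG g(u)$ is a contraction of $\XX_\sigma$. Its fixed point $u$ is Lipschitz in $X_0$ and continuous in $(c,h)$. It solves \eqref{eq:main}, and hence it is smooth. We define $\UU(X_0)=u(0)$.

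Translates of $u$ are again fixed points, so $u(x)=\UU(X(x))$ and $X$ solves \eqref{eq:sys}. As \eqref{eq:sys} has a Lipschitz vector field, all of its solutions arise in this way. By the claim, so does every solution of \eqref{eq:main} in $\XX_\sigma$. If a bounded function has a limit at one end, its translates converge to that limit in $\XX_\sigma$. Since $g$ is odd and $g(u+2\pi)=g(u)+2\pi$, item (2) follows.

Let $u_1=u-u_{X_0}=\GG g(u)$. We have $|g'(u)|\le\min\{2,|u|\}$. So on $\{|X_0|\le\varrho\}$ the map $X_0\mapsto u_1\in\XX_{2\sigma}$ has Lipschitz constant $\OO(\eps^2\min\{1,\varrho\})$, and it vanishes at $0$. Solving $L(D)u_1=h^2g(u)$ for $u_1''$ gives the same bound with values in $C^2[-1,1]$. This proves item (1).

For item (4), take $X^\aux$ from the claim, with $u=U$ and $\fg=g(U)-h^{-2}F$. It tends to $0$ at $-\infty$, as above. The pair $(U-U(0),\fg-U(0))$ is odd, which gives the values at $x=0$. The translate $U(x+\cdot)$ satisfies the fixed point equation for $X_0=X^\aux(x)$, up to an error $\OO(\sup|F|)$ in $\XX_\sigma$. This gives the bound on $U-\UU(X^\aux)$.

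\subsection{The first integral}

The value of $H$ is determined by $X=X(0)$, and the formula for $Q$ shows that it is invariant under the symmetries. By \eqref{eq:Q}, the quadratic form
\[
H_2(X)=Q[u_X'](0)-\tfrac12h^2u_X(0)^2
\]
is invariant under the linear part of \eqref{eq:sys}. Hence it is a combination of $p^2-\eps^2q^2$ and $|Z|^2$. For $u_X=\cos kx$ with $L(k)=0$, direct integration gives
\[
H_2=\tfrac12k\sin k-(1-\cos k)-\tfrac12h^2=\tfrac14kL'(k).
\]
Taking $k=i\eps$ and $k=\omega$, we find $2ah^{-2}H_2=p^2-\eps^2q^2-\gamma^2|Z|^2$. So \eqref{eq:G1} holds with
\[
G_1=2ah^{-2}\big(Q[u_X'+u_1']-Q[u_X']\big)+a\big(u_X^2-2+2\cos u\big),
\]
evaluated at $x=0$. The stated Lipschitz bound follows from the one for $u_1$.

On $[-1,1]$ we have $|u_X'|\lesssim\eps^2|q|+|p|+|Z|$ and $|u_1'|\lesssim\eps^2|X|$. At $x=0$ we have $u_X=q+\Rp Z$ and $u=q+\OO(|Z|+\eps^2|X|)$. Therefore
\[
G_1=\eps^2\big(q^2-4\sin^2(q/2)\big)+\OO\big(\eps^2|X|(\eps^2|X|+|p|+|Z|)\big).
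\]
Since $\eps|X|\le\eps|q|+|p|+|Z|$, this implies \eqref{eq:G2}. \qed

\section{Proof of Proposition \ref{prop:pos}}\label{app:pos}

We have $L_0>0$ on $(0,k_0)$. So $K(k_1,k_2)>0$ for $k_1,k_2\in(0,k_0)$, and $M>0$ in the interior of $\DD_k$ for $0<k\le k_0$. The function $\rho$ is continuous and $\rho(0)=2$. If it had a first zero $k<k_0$, the left side of \eqref{eq:inner} would vanish there while the right side would be positive. Hence $\rho>0$ on $[0,k_0)$, and the integral defining $\Theta(c)$ is positive. \qed

\end{document}
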